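# Eternal mean convex flows in ℝ³ of finite entropy are convex or the reapernoid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a connected, properly embedded, strictly mean convex eternal mean curvature flow in ℝ³ with finite entropy is either convex or the Mramor–Payne flow out of a catenoid. This removes the finite total curvature type hypothesis from a theorem of Mramor. It also answers his questions on uniqueness and on flows of topological planes. The main ingredients are a convexity theorem for possibly collapsed ancient flows and a uniqueness theorem for flows out of noncompact minimal surfaces.

## 1. Introduction

A *flow* will mean a smooth solution $F:M\times(-\infty,T)\to\mathbb R^3$ of
$$\partial_tF=-H\nu,\qquad H>0,$$
where $M$ is a connected surface without boundary and $(p,t)\mapsto(F(p,t),t)$ is a proper embedding into $\mathbb R^3\times(-\infty,T)$. No curvature bound is assumed. The flow is *eternal* if $T=\infty$. It has *finite entropy* if $|M_t\cap B_r(x)|\le Dr^2$ for some $D$ and all $x,r,t$, where $|\cdot|$ denotes area.

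Let $K_t$ be the closed region bounded by $M_t$ with outer normal $\nu$, and put
$$\Omega=\bigcup_tK_t .$$
The flow is *convex* if every $K_t$ is convex.

### Previous results

Mramor and Payne [MP] constructed an eternal flow of bounded curvature, the *reapernoid*, which converges uniformly to a catenoid from the outside as $t\to-\infty$. The best classification I know of is the following.

**Theorem (Mramor [Mr]).** *Suppose an eternal flow has finite entropy and finite topology, and that $\sup_R\limsup_{t\to-\infty}\int_{M_t\cap B_R}|A|^2<\infty$. Then either $M_t$ converges to a catenoid from the outside as $t\to-\infty$, or $M$ is homeomorphic to $\mathbb R^2$.*

Mramor leaves open whether the flow out of the catenoid is unique, what the geometry is in the second case, and whether the second case can occur with bounded total curvature.

Ancient flows out of minimal surfaces of finite total curvature were constructed in [MP, Ha, CHL]. Uniqueness theorems are known near compact minimal surfaces [ChM, BF], asymptotically conical shrinkers [CCMS] and certain stable minimal cones [P]. For the catenoid, [MP] determines the asymptotics of symmetric eternal flows of bounded curvature.

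Convexity of mean convex ancient solutions is known for blow-up limits of compact flows [HS, W2], for noncollapsed flows [HK], under curvature pinching hypotheses [La, Ch], under low entropy or cylindrical asymptotics [CHH, BL], and for translators in $\mathbb R^3$ [SX].

### New results

**Theorem 1.** *An eternal flow of finite entropy is either convex or, up to a rigid motion, a parabolic dilation and a time translation, the reapernoid. If $\int_{M_t}H^2<\infty$ for a single $t$, it is the reapernoid.*

Nothing is assumed about topology or total curvature. Mramor's first alternative becomes a single flow. His second consists of convex flows, all of infinite total curvature.

The proof uses three theorems about ancient flows.

**Theorem 2.** *If $\Omega$ is convex, then the flow is convex.*

There is no hypothesis here on entropy, topology, curvature or noncollapsing. The theorem applies, for example, whenever $\Omega$ is a slab or all of $\mathbb R^3$.

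**Theorem 3.** *Suppose a flow has finite entropy and finite genus and is not convex. Then $\Omega$ is one side of a connected, nonflat, properly embedded minimal surface $\Sigma$ of finite total curvature. Moreover $M_t\to\Sigma$ locally smoothly, with multiplicity one, as $t\to-\infty$.*

**Theorem 4.** *Let $\Sigma$ be a connected, nonflat, properly embedded minimal surface of finite total curvature whose ends have pairwise distinct logarithmic growth rates. Any two flows for which $\Omega$ is the same side of $\Sigma$ agree, after a time translation, as long as both are defined.*

Theorem 4 assumes no uniformity or rate of convergence. The catenoid satisfies its hypothesis. With the López–Ros theorem, Theorems 3 and 4 therefore show that *a flow of genus zero and finite entropy is either convex or one of the two flows out of a catenoid.*

By [Wa, BN, BLL, BC], a convex eternal flow is the bowl soliton or lies in a slab. There are many convex flows in slabs [BLT2], and we do not classify them.

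## 2. Preliminaries

Any given time can be translated to $0$, so we assume $T>0$. Let $\mathcal M$ be the spacetime track. For $X=(x,t)$ put
$$\rho_X(y,s)=\frac{e^{-|y-x|^2/4(t-s)}}{4\pi(t-s)},\qquad \Theta(X,r)=\int_{M_{t-r^2}}\rho_X .$$
The limit of $\Theta(X,r)$ as $r\to0$ is the *density* at $X$. For finite entropy, the limit as $r\to\infty$ is independent of $X$ and is called the *density at infinity*.

Besides standard parabolic theory, we use the following results. In (F1) and (F2), area ratios are assumed uniformly bounded.

**(F1) Monotonicity** [Hu, EH1].
$$\frac d{ds}\int f\rho_X=\int(\partial_s-\Delta)f\,\rho_X-\int f\Big|\vec H+\frac{(y-x)^\perp}{2(t-s)}\Big|^2\rho_X .$$
Thus $\Theta(X,\cdot)$ is nondecreasing, and is constant only where the flow is self-similar about $X$. These two consequences also hold for Brakke flows. A nonnegative subsolution $f$ of the heat equation with polynomial growth satisfies $f(X)\le\int_{M_s}f\rho_X$ for $s<t$.

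**(F2) Compactness and regularity** [Br, I1, W3]. A sequence of smooth flows subconverges to an integral Brakke flow. The tracks converge to its spacetime support, where the density is at least $1$. Near a point of density $1$, called *regular*, the convergence is smooth with multiplicity one. There are $\varepsilon_0\in(0,4/e-1)$ and $c>0$ such that, if $X\in\mathcal M$ and $\Theta(X,r)\le1+\varepsilon_0$, then the flow is a single graph in the backward parabolic ball of radius $cr$ about $X$, with scale-invariant bounds on all derivatives.

**(F3) Ilmanen's regularity theorem** ([I2]; see also [BK, Lemma 2.13] and [MS, Theorem 2.8]). Let $\sigma\in\{0,1\}$. Let $S_j\subset\mathbb R^3$ be properly embedded surfaces with uniformly bounded genus and area ratios, and suppose $\int_{S_j\cap B_R}|\vec H+\frac\sigma2x^\perp|^2\to0$ for all $R$. Then any varifold limit is a smooth properly embedded surface satisfying $\vec H+\frac\sigma2x^\perp=0$, with locally constant integer multiplicity. Also, by the local Gauss–Bonnet estimate of [I2], a properly embedded minimal surface with finite genus and bounded area ratios has finite total curvature.

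**(F4) Shrinkers** [Hu, CM]. A connected, properly embedded self-shrinker in $\mathbb R^3$ with $H\ge0$ and polynomial area growth is a plane, a round sphere or a round cylinder. Their Gaussian areas are $1$, $4/e$ and $\sqrt{2\pi/e}$.

**(F5) Minimal surfaces.** A complete, connected, two-sided stable minimal surface in $\mathbb R^3$ is a plane [FS]. A disconnected properly embedded minimal surface is a union of planes [HM]. The catenoid is the only nonflat complete embedded minimal surface of genus zero and finite total curvature [LR].

**(F6) Integral varifolds.** If an integral varifold has locally bounded first variation, its mean curvature is almost everywhere normal [Br]. On any smooth surface, it agrees almost everywhere (for the weight measure) with the mean curvature of that surface [Me].

**(F7) Pancakes** [BLT1]. For each $w>0$ there is a compact, convex, rotationally symmetric ancient solution that exhausts a slab of width $w$. Its radius is $(\pi/w+o(1))|t|$ as $t\to-\infty$.

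**(F8) Uniqueness** [CY]. Complete mean curvature flows with bounded second fundamental form are determined by their initial data.

Since $H>0$, each line $\{x\}\times(-\infty,T)$ crosses $\mathcal M$ transversally and always in the same direction, hence at most once. So $K_t\subset\operatorname{int}K_s$ for $s<t$, the set $\Omega$ is open and connected, and the surfaces $M_s$, $s\le t$, foliate $\Omega\setminus\operatorname{int}K_t$. Moving along $F$ deformation retracts $\Omega$ onto $K_t$.

The first lemma is White's one-sided minimization property [W1].

**Lemma 2.1.** *Let $E$ be a bounded open set with $|\partial E|<\infty$. If $\overline E\subset\Omega$, or if $\Omega$ is convex, then*
$$|M_t\cap E|\le|\partial E\setminus\operatorname{int}K_t|.\tag{2.1}$$

*Proof.* The unit normal field of the foliation has $\operatorname{div}\nu=H>0$. If $\overline E\subset\Omega$, the divergence theorem on $E\setminus K_t$ gives (2.1).

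If $\Omega$ is convex, choose a smooth convex open set $C\Subset\Omega$ containing $K_t\cap\overline E$, with $|\partial C\cap\partial E|=0$. The same argument, using the gradient of $\operatorname{dist}(\cdot,C)$, gives $|\partial C\cap E|\le|\partial E\setminus C|$. Combine this with (2.1) for $E\cap C$. ∎

**Lemma 2.2.** *If one side of $M_t$ has trivial first homology, then $M$ has genus zero.*

*Proof.* Otherwise there are closed curves $a,b\subset M_t$ meeting once, transversally. Let $+$ denote a push-off into the given side and $-$ a push-off into the other. Then $\operatorname{lk}(a^+,b)=0$ and $\operatorname{lk}(a^-,b)=\operatorname{lk}(a,b^+)=0$. But $\operatorname{lk}(a^+,b)-\operatorname{lk}(a^-,b)=\pm1$. ∎

When $\Omega$ is one side of a smooth properly embedded surface $\Sigma$, we write $N$ for the normal pointing into $\Omega$ and $d=\operatorname{dist}(\cdot,\Sigma)$, regarded as a function on $\Omega$.

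**Lemma 2.3.** *In this situation, suppose the entropy is finite. Let $q_j\in\Sigma$ and $t_j\le0$. Suppose $\Sigma-q_j$ converges smoothly with multiplicity one in a ball $B$ about $0$. Suppose also that, for each $\delta>0$,*
$$\{d\ge\delta\}\cap(q_j+B)\subset K_{t_j}\quad\text{for large }j.$$
*Then near $0$ the flows $M_{t_j+t}-q_j$, $-1\le t\le0$, converge smoothly with multiplicity one to the same surface. In particular, $M_t\to\Sigma$ locally smoothly with multiplicity one as $t\to-\infty$.*

*Proof.* For a small disc $D\subset\Sigma$ near $q_j$, apply (2.1) at any time $\le t_j$ to
$$E=\{q+sN(q):q\in D,\ \epsilon<s<2\delta\}.$$
The top face lies in $\operatorname{int}K_{t_j}$. As $\epsilon\to0$, the right side of (2.1) is therefore at most $|D|+O(\delta)$. Hence every limit of the area measures is bounded by the area measure of the limit surface.

The Gaussian ratios at a fixed small scale are thus eventually below $1+\varepsilon_0$. The flow approaches every point of the limit surface, because it separates $\Sigma$ from $\{d=2\delta\}$. Now apply (F2). ∎

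## 3. Proof of Theorem 2

Assume $\Omega$ is convex. By Lemma 2.1, $|M_t\cap B_r|\le4\pi r^2$. Since $K_t$ is contractible, Lemma 2.2 shows that $M$ has genus zero.

Lemmas 3.1–3.3 adapt White's expanding hole and sheeting arguments [W1] to this setting. For the blow-ups considered in [W1], planes of multiplicity two are ultimately excluded. Here they do occur, and Sections 3.2 and 3.3 deal with them.

### 3.1 Limit flows

A *limit flow* $\mathcal N$ is a Brakke limit of flows $\mathcal M^j$ obtained from $\mathcal M$ by spacetime translations and parabolic dilations. We consider it on the open interval $(-\infty,b)$, where $b$ is the limit of the final times. By a diagonal argument, limits of translates and dilates of limit flows are limit flows.

After passing to a subsequence, each component of the complement of $\operatorname{spt}\mathcal N$ lies, on compact subsets, eventually inside or eventually outside the regions $K^j_t$. Let $\mathcal U$ be the union of the inside components and $\mathcal W$ the union of the outside ones. Then $\mathcal K=\mathcal U\cup\operatorname{spt}\mathcal N$ is the limit of the regions. The time slices $\mathcal K_t$ and $\mathcal U_t$ are nonincreasing in $t$.

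A *double plane* is a static plane of multiplicity two.

**Lemma 3.1.** *Suppose a nonempty limit flow is self-similar about $(0,0)$ for $t<-c$, where $c\ge0$. For these times it is one of the following:*

- *a plane of multiplicity one;*
- *a sphere or cylinder of multiplicity one, with $\mathcal K_t$ the enclosed solid;*
- *a double plane $P$, with $\mathcal K_t=P$.*

*Proof.* By (F1) and (F3), the support is $\sqrt{-t}\,S$ for a smooth properly embedded shrinker $S$. Let $S_0$ be a component of $S$. Each side of $S_0$ belongs entirely to $\mathcal U$ or entirely to $\mathcal W$. Applying (2.1) to thin normal neighbourhoods of discs shows that the multiplicity of $S_0$ is at most the number of its sides belonging to $\mathcal W$.

Wherever $\vec H\ne0$, monotonicity of $\mathcal K_t$ and $\mathcal U_t$ shows that the surface moves into $\mathcal U$ and leaves $\mathcal W$ behind. So $\vec H$ always points to the same side. By (F4), $S_0$ is a plane, sphere or cylinder, with the stated multiplicity and sides. Any two such shrinkers intersect, so $S=S_0$. ∎

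Let $\lambda$ be the density at infinity of $\mathcal M$. Since $H>0$, we have $\lambda\ne1$. Lemma 3.1 applied to a blow-down gives $\lambda\in\{4/e,\sqrt{2\pi/e},2\}$. Hence every Gaussian ratio of every limit flow is at most $2$, and
$$\Theta((x,t),r)=2\ \Longrightarrow\ \text{the limit flow is a double plane through $x$ before time } t-r^2.\tag{3.1}$$

We also use the following observation. A nonempty open and closed piece of a limit flow, with density at infinity at most $1$, is a static plane. Indeed, (F1) makes it a plane in the past of each of its points. It cannot vanish, because all its points are regular.

**Lemma 3.2.** *Suppose $\{x\}\times[a,c]\subset\operatorname{spt}\mathcal N$, where $a<c<b$. Then on $(-\infty,c)$ the flow $\mathcal N$ is a static plane, a double plane, or two static parallel planes.*

*Proof.* Consider any point of a nondegenerate vertical segment in the support, possibly an endpoint. A tangent flow there contains half of the time axis in its support. Spherical and cylindrical tangent flows miss that axis for $t<0$. They are empty for $t>0$, since $\mathcal K_t$ then lies in a line. So by Lemma 3.1 the density at such a point is $1$ or $2$.

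If some point with time at most $c$ has density $2$, then (3.1) gives $\mathcal U=\emptyset$. There are then no regular points. So $(x,c)$ has density $2$, and (3.1) finishes the proof.

Assume there is no such point. Let $Z$ be the set of regular points with time at most $c$ at which $H=0$. Then $(x,c)\in Z$. By the strong maximum principle for $H\ge0$, the flow is static in a backward neighbourhood of each point of $Z$.

It follows that $Z$ contains the whole backward vertical ray from each of its points. Indeed, a finite lower endpoint of a maximal vertical segment in $Z$ would be regular by the first paragraph. It would lie in $Z$ by continuity, and the segment would extend. Thus
$$Z_c=\{y:\{y\}\times(-\infty,c]\subset\operatorname{spt}\mathcal N\}.$$
This set is closed, and it is open in the regular part of the time slice. It is therefore a smooth properly embedded minimal surface.

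By (2.1), small compactly supported deformations of $Z_c$ towards $\mathcal W$ do not decrease area. The second variation is thus nonnegative on nonnegative functions, and hence on all functions. By (F5), $Z_c$ contains a plane $P$.

Up to time $c$, this static plane is an open and closed piece of $\mathcal N$. The remainder has density at infinity at most $1$. So it is empty or a static plane disjoint from $P$. ∎

**Lemma 3.3.** *Suppose $\mathcal M^j$ converges to a double plane $P$ on $(-\infty,c)$. Then, on compact subsets of $\{t<c\}$, $\mathcal M^j$ eventually consists of two graphs converging smoothly to $P$, with $K^j_t$ between them.*

*Proof.* **Step 1: holes expand.** We claim that there is $\eta\in(0,2-\sqrt{2\pi/e})$ with the following property. If $\Theta((x,t),r)\ge2-\eta$, $t'\ge t$, $t'+2r^2<T$, and $K_{t'}$ misses $B_r(x)$, then $K_{t'+r^2}$ misses $B_{2r}(x)$.

Otherwise take counterexamples with $\eta\to0$, normalized so that $x=0$ and $r=1$. By (3.1), the regions at time $t-2$ subconverge to a plane through $0$. By nesting, a limit flow based at $(0,t')$ is supported in this plane during $(0,2)$, and it misses $B_1$.

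For almost every time its mean curvature is normal, by (F6). So its multiplicity on the plane has zero distributional gradient. The multiplicity is therefore constant, and hence zero. Thus $M_{t'+1}$ eventually misses $B_2$. So does $K_{t'+1}$, since it does not contain $0$. This is a contradiction.

**Step 2: the flow at a critical scale.** Let $X_j=(x_j,t_j)\in\mathcal M^j$ converge to a point with time $t_\infty<c$. Choose $s_j$ with $\Theta(X_j,s_j)=2-\eta$. Then $s_j\to0$. We claim that
$$s_j|A|(X_j)\to0.\tag{3.2}$$

Fix $\tau>0$ with $t_\infty+5\tau<c$. For large $j$, the region $K^j_{t_j+\tau}$ meets $B_{s_j}(x_j)$. Otherwise, applying Step 1 at the scales $s_j,2s_j,4s_j,\dots$ would show that $K^j_{t_j+2\tau}$ misses $B_{\sqrt\tau/2}(x_j)$. This contradicts convergence to $P$.

Rescale about $X_j$ by $1/s_j$ and pass to a subsequence. We obtain an eternal limit flow $\mathcal N$ with $0\in\operatorname{spt}\mathcal N$ and $\Theta(0,1)=2-\eta$. Its support meets $\overline B_1$ at all positive times.

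Since $\mathcal K_t$ and $\mathcal U_t$ are monotone, the slices of the support converge as $t\to\infty$ to a nonempty set $Y\subset\bigcap_t\mathcal K_t$. A limit of forward time translates of $\mathcal N$ has support $Y\times\mathbb R$. By Lemma 3.2, $Y$ contains a plane $P'$. There are two cases.

- Suppose $P'\times\mathbb R$ meets $\operatorname{spt}\mathcal N$ at a point $(y,s)$. Then $\{y\}\times[s,\infty)$ lies in $\mathcal K\setminus\mathcal U=\operatorname{spt}\mathcal N$, and Lemma 3.2 applies to $\mathcal N$.
- Otherwise $P'$ divides $\mathcal N$ into two pieces. By Lemma 3.1 and the choice of $\eta$, a blow-down of $\mathcal N$ is a double plane. So $\mathcal K$ does not contain a static half-space, and both pieces are nonempty. Their densities at infinity are at least $1$ and sum to $2$. Hence both are static planes.

In both cases $\mathcal N$ is static and planar. Since $1<\Theta(0,1)<2$, it consists of two distinct planes of multiplicity one. The convergence is therefore smooth, which proves (3.2).

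**Step 3: curvature bounds.** Suppose the curvatures of $\mathcal M^j$ are unbounded on a compact subset of $\{t<c\}$. Point selection gives points $X_j$ in a slightly larger compact subset with $Q_j=|A|(X_j)\to\infty$, and with $|A|\le2Q_j$ on the backward parabolic ball of radius $1/Q_j$ about $X_j$.

Rescale about $X_j$ by $Q_j$. By (3.2), all Gaussian ratios of the limit about the origin are at least $2-\eta$. Applying Lemma 3.1 to a tangent flow shows that they all equal $2$. So the limit is a double plane for $t<0$. However, the curvature bound gives smooth convergence of the sheet through the origin up to time $0$, and $|A|=1$ there. This is a contradiction.

The curvatures are thus locally bounded, so $\mathcal M^j$ is a union of smoothly converging graphs over $P$. There are two of them, since the multiplicity is two. The region $K^j_t$ lies between them, since $\mathcal K_t=P$. ∎

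### 3.2 The collapsed region

The next lemma shows that all two-sheeted regions, at every location and scale, are nearly parallel to one plane. It also bounds their scale from below.

**Lemma 3.4.** *Suppose $\lambda=2$. There are a unit vector $e$ and constants $\eta_1,c_1>0$ with the following property. Let $X=(x,t)\in\mathcal M$ with $t\le0$, and suppose $\Theta(X,r/2)\ge2-\eta_1$. Then:*

1. *the normal line of $M_{t-r^2}$ at a point nearest to $x$ makes an angle less than $1/10$ with $\mathbb Re$;*
2. *$r\ge c_1/(1+|x|)$.*

*Proof.* Translate $X$ to the origin. We will choose an absolute constant $\Lambda\ge16$, then $\delta\ll1/\Lambda$, and then $\eta_1$. The constants $C$ and $C_0$ below are independent of these choices.

Let $s\ge r$ and $R=\Lambda s$. By (3.1), Lemma 3.3 and compactness, the following holds if $\eta_1$ is small. In suitable orthogonal coordinates $(y,z)$, depending on $s$, the flow in
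$$\{|y|\le3R,\ |z|\le3R\}\times[-9R^2,-s^2]$$
consists of two graphs $v_-<v_+$, with the enclosed region between them, and
$$\sum_{i=0}^3R^{i-1}|D^iv_\pm|\le\delta .$$
By nesting, the origin lies between the graphs. We define three quantities that do not depend on the coordinates:

- $w(s)$ is the sum of the distances from $0$ to the two sheets of $M_{-s^2}\cap B_s$;
- $\alpha(s)=s\sup_{M_{-s^2}\cap B_s}|A|$;
- $\ell(s)$ is the normal line of $M_{-s^2}$ at a point nearest to $0$.

Put $\beta(s)=w(s)/s+\alpha(s)$.

The positive function $u=v_+-v_-$ solves a uniformly parabolic linear equation with drift at most $C/R$ and no zeroth-order term. The Harnack inequality gives
$$w(R)\le\sup_{|y|\le R}u(y,-R^2)\le Cu(0,-s^2)\le C_0w(s).\tag{3.3}$$

At time $-R^2$ we have $|D^2v_\pm|\le2\alpha(R)/R$ on $\{|y|\le R/2\}$. Since $u>0$ and $u(0,-R^2)\le2w(R)$, it follows that $|Du(0,-R^2)|\le C\beta(R)$. Let $h$ be the affine function tangent to $v_-(\cdot,-R^2)$ at $0$. Then
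$$|v_\pm-h|+R|D(v_\pm-h)|\le CR\beta(R)\quad\text{on }\{|y|\le R/2\}\text{ at time }-R^2 .$$

By nesting, the bound on $|v_\pm-h|$ persists until time $-s^2$. The functions $v_\pm-h$ solve equations of the form $\partial_tf=a^{ij}D_{ij}f$ with controlled coefficients. Interior Schauder estimates give
$$|D(v_\pm-h)|+R|D^2v_\pm|\le C\beta(R)\quad\text{on }\{|y|\le R/4\}\text{ at time }-s^2 .$$
After enlarging $C_0$, we obtain
$$\alpha(s)\le\frac{C_0}\Lambda\beta(R),\qquad\angle(\ell(s),\ell(R))\le C\beta(R).\tag{3.4}$$

Fix $\Lambda=\max(16,C_0^2)$, so that $C_0/\Lambda\le1/4$, and put $s_k=\Lambda^kr$. By (3.3),
$$w(s_k)/s_k\le4^{-k}w(r)/r\le C4^{-k}\Lambda\delta .$$
Also $\alpha(s_k)\le C\delta$ for every $k$. Sum the first inequality of (3.4) over finitely many $k$, and absorb the terms $\alpha(s_{k+1})/4$ into the left side. This gives
$$\sum_k\beta(s_k)\le C\Lambda\delta .$$
For small $\delta$, the lines $\ell(s_k)$ therefore converge to a line within angle $1/10$ of $\ell(r)$.

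Every scale $s\geq r$ is within a factor $\Lambda$ of some $s_k$. So, by Lemma 3.3, the limiting line is normal to every blow-down of $\mathcal M$. Blow-downs do not depend on the base point, so this line is independent of $X$ and $r$. This proves (1).

For (2), return to the original coordinates and fix a ball $B_{r_0}(x_0)\subset K_0$. Let $k\ge0$ be the least index with $s_k\ge|x-x_0|+r_0$. If $k=0$, then $r\ge r_0$. Otherwise $s_k\le\Lambda(|x-x_0|+r_0)$. The ball lies between the two sheets at time $t-s_{k+1}^2$, so (3.3) gives
$$2r_0\le C_0w(s_k)\le C_0^{k+1}w(r)\le C\Lambda^{k/2}r=C(s_kr)^{1/2}.$$
Hence $r\ge cr_0^2/s_k$, which proves (2). ∎

Since $\lambda>1+\varepsilon_0$, for each $X\in\mathcal M$ we can choose $r(X)$ with $\Theta(X,r(X))=1+\varepsilon_0$. By (F2), $|A|(X)\le C/r(X)$. Put
$$\mathcal M^-=\mathcal M\cap\{t\le0\},\qquad G=\{X\in\mathcal M^-:r(X)H(X)<\varepsilon\}.$$

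**Lemma 3.5.** *For small $\varepsilon>0$, either $G$ is empty, or $\lambda=2$ and*
$$|\nu\cdot e|\ge0.9,\qquad|A|\le C(1+|x|)\qquad\text{on }G.$$

*Proof.* Take any sequence $X_j\in\mathcal M^-$ with $r(X_j)H(X_j)\to0$, and rescale about $X_j$ by $1/r(X_j)$. By (F2), a subsequence converges smoothly in a backward neighbourhood of the origin. The limit has $H(0,0)=0$, so it is static there by the strong maximum principle.

By Lemma 3.2 and the equality $\Theta(0,1)=1+\varepsilon_0$, the limit for $t<0$ consists of two parallel planes. One contains $0$, and their distance $d_0$ is determined by $e^{-d_0^2/4}=\varepsilon_0$. In particular, such a sequence can exist only if $\lambda=2$.

Fix $R_0$ with $1+e^{-d_0^2/R_0^2}>2-\eta_1$. For large $j$, Lemma 3.4 applies at $X_j$ with $r=R_0r(X_j)$. The angle between the normal line in its part (1) and $\nu(X_j)$ tends to zero.

Since the sequence was arbitrary, for small $\varepsilon$ every $X\in G$ satisfies $\angle(\mathbb R\nu,\mathbb Re)<1/5$ and $R_0r(X)\ge c_1/(1+|x|)$. ∎

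### 3.3 Convexity

Fix $\varepsilon$ as in Lemma 3.5. Let $k_1\le k_2$ be the principal curvatures, and put
$$\kappa=\sup_{\mathcal M^-\setminus G}(-k_1/H)_+,$$
with $\kappa=0$ if this set is empty. We have $\kappa<\infty$, since $|A|\le CH/\varepsilon$ outside $G$.

**Claim.** *The function $f=(-k_1-\kappa H)_+$ vanishes on all of $\mathcal M^-$.*

*Proof.* We have $\{f>0\}\subset G$, so we may assume $\lambda=2$. The closure of $\{f>0\}$ contains no umbilic points. Away from umbilic points, in a principal frame,
$$(\partial_t-\Delta)(k_1+\kappa H)=|A|^2(k_1+\kappa H)+\frac{2\sum_i(\nabla_iA_{12})^2}{k_2-k_1}.\tag{3.5}$$
Thus $(\partial_t-\Delta)f\le|A|^2f$ where $f>0$. On this set, $n=|\nu\cdot e|\ge0.9$ satisfies
$$(\partial_t-\Delta)n=|A|^2n,\qquad|\nabla n|^2\le|A|^2(1-n^2).$$

In the spirit of Ecker and Huisken [EH2], put $\Phi=f^4n^{-8}$ where $f>0$, and $\Phi=0$ elsewhere. This function is $C^2$. Writing $a=\nabla\log f$ and $b=\nabla\log n$, we find
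$$\frac{(\partial_t-\Delta)\Phi}\Phi\le-4|A|^2-12|a|^2+64\,a\cdot b-72|b|^2\le-4|A|^2+\frac{40}3|b|^2\le0,$$
since $|b|^2\le|A|^2/4$. So $\Phi$ is a nonnegative subsolution of the heat equation. By Lemma 3.5, $\Phi\le C(1+|x|)^4$.

Let $m(r)$ be the supremum of $\Phi$ over $\{|x|\le r,\ -r^2\le t\le0\}$. Since $m(r)/r^5\to0$, we can choose $r_j\ge j$ maximizing this quotient on $[j,\infty)$ up to a factor $2$. Then
$$m(Lr_j)\le2L^5m(r_j)\qquad\text{for all }L\ge1 .$$
Apply (F1) from time $-2r_j^2$, and use this inequality to estimate the Gaussian tail. For a fixed large $L$ we get
$$m(r_j)\le2\sup_{M_{-2r_j^2}\cap B_{Lr_j}}\Phi+\tfrac12m(r_j).$$
We have $\Phi\le C|A|^4$, so the supremum on the right tends to zero by Lemma 3.3 applied to the blow-down. Hence $m(r_j)\to0$. Since $m$ is nondecreasing, $\Phi\equiv0$. ∎

We finish as in [W2]. Suppose $\kappa>0$. Choose $X_j\in\mathcal M^-\setminus G$ with $-k_1/H\to\kappa$, and rescale about $X_j$ by $1/r(X_j)$. By (F2) we obtain a smooth limit in a backward neighbourhood of the origin, with $H(0,0)\ge\varepsilon$.

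On this limit $k_1+\kappa H\ge0$ by the Claim, with equality at $(0,0)$. The strong maximum principle in (3.5) gives $\nabla_iA_{12}=0$ nearby. So the principal frame is parallel, and the Gauss curvature vanishes. This contradicts $k_1<0<k_2$.

Hence $k_1\ge0$ for $t\le0$. The closed, connected, locally convex set $K_0$ is therefore convex. Time $0$ was arbitrary, so Theorem 2 follows. ∎

## 4. The limits as $t\to\pm\infty$

In this section the flow has finite entropy. The surfaces $M_t$ are disjoint and move with speed $H$, so the coarea formula gives
$$\int_{-\infty}^T\int_{M_t\cap B_R}H\,dt\le\operatorname{vol}(B_R).\tag{4.1}$$
For $\phi\in C_c^\infty(\mathbb R^3)$, the area measures $\mu_t$ satisfy
$$\frac d{dt}\mu_t(\phi)=-\int\phi H^2-\int HD_\nu\phi .$$
With (4.1) and the area bound, this shows that $\int_{-\infty}^T\int_{M_t\cap B_R}H^2\,dt<\infty$. Hence $\mu_t$ converges to a measure $\mu_{-\infty}$ as $t\to-\infty$. If the flow is eternal, it also converges to a measure $\mu_\infty$ as $t\to\infty$.

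Put $W=\bigcup_t(\mathbb R^3\setminus K_t)$, an open connected set. By nesting, $M_t$ converges locally in the Hausdorff sense to $\partial\Omega$ as $t\to-\infty$, and to $\partial W$ as $t\to\infty$. The inequality $\Theta(X,r)\ge1$ for $X\in\mathcal M$ passes to these limits for every $r$. Therefore
$$\operatorname{spt}\mu_{-\infty}=\partial\Omega,\qquad\operatorname{spt}\mu_\infty=\partial W .$$

**Proof of Theorem 3.** Choose $t_j\to-\infty$ with $\int_{M_{t_j}\cap B_j}H^2\to0$. By (F3), $\Sigma=\partial\Omega$ is a smooth properly embedded minimal surface, possibly empty. The set $\Omega$ is a component of its complement.

If $\Sigma$ were empty or a union of planes, then $\Omega$ would be convex, and so would the flow, by Theorem 2. By (F5), $\Sigma$ is therefore connected and nonflat. Lemma 2.3 gives smooth convergence with multiplicity one. Thus the genus of $\Sigma$ is at most that of $M$, and $\Sigma$ has finite total curvature by (F3). ∎

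The idea of reading off the topology from the forward limit is Mramor's [Mr]. We identify that limit by a parabolic version of the logarithmic substitution in [FS].

**Proposition 4.1.** *For an eternal flow of finite entropy, $M$ has genus zero, and $\bigcap_tK_t$ is empty or contains a plane.*

*Proof.* Let $g(H)=\log\frac H{1+H}$. Then
$$g<0,\qquad Hg'=\frac1{1+H},\qquad g''\le-(g')^2,\qquad H|g|\le\sqrt H .$$
For $\phi\in C_c^\infty(\mathbb R^3)$ put $I(t)=\int_{M_t}\phi^2g(H)\le0$. Using $\partial_tH=\Delta H+|A|^2H$, we compute
$$\begin{aligned}
I'&=\int\Big(\frac{\phi^2|A|^2}{1+H}-\phi^2g''|\nabla H|^2-2\phi g'\nabla\phi\cdot\nabla H-\phi^2gH^2-2\phi gHD_\nu\phi\Big)\\
&\ge\int\frac{\phi^2|A|^2}{1+H}-\int|D\phi|^2-C_\phi\int_{M_t\cap\operatorname{spt}\phi}\sqrt H .
\end{aligned}$$

Average over $[0,\tau]$ and let $\tau\to\infty$. The average of $I'$ is at most $-I(0)/\tau$, which tends to zero. The average of the last term tends to zero by (4.1). By quadratic area growth, a logarithmic cutoff equal to $1$ on $B_R$ makes $\sup_t\int_{M_t}|D\phi|^2$ arbitrarily small. Hence, for every $R$,
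$$\frac1\tau\int_0^\tau\int_{M_t\cap B_R}\Big(\frac{|A|^2}{1+H}+H\Big)dt\to0 .$$
By the Cauchy–Schwarz inequality, there are $t_j\to\infty$ with $\int_{M_{t_j}\cap B_R}|A|\to0$ for all $R$.

Let $V$ be a varifold limit of $M_{t_j}$. Its weight is $\mu_\infty$. Let $\xi\in\mathbb R^3$, and let $\psi(x,P)$ be a smooth compactly supported function on the Grassmann bundle. The divergence theorem for $\psi(x,T_xM_{t_j})\,\xi^\top$ gives, in the limit,
$$\int D_x\psi\cdot\pi_P\xi\;dV(x,P)=0,$$
where $\pi_P$ is orthogonal projection. So $V$ is invariant under all the maps $(x,P)\mapsto(x+\pi_P\xi,P)$.

Consequently each point of $\partial W$ lies on a plane contained in $\partial W$. This proves the second assertion, since $\bigcap_tK_t=\mathbb R^3\setminus W$. It also shows that the connected open set $W$ has a supporting plane at each boundary point, so $W$ is convex.

Moving backward along $F$ deformation retracts $W$ onto $\mathbb R^3\setminus\operatorname{int}K_0$. Lemma 2.2 now gives genus zero. ∎

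## 5. Proof of Theorem 4

By [Sc], in suitable coordinates $(y,z)$ the $n\geq2$ ends of $\Sigma$ are graphs
$$z=a_i\log|y|+b_i+O(|y|^{-1}),$$
with the corresponding derivative estimates, and $\sum a_i=0$. By hypothesis we may order them so that $a_1<\dots<a_n$. Thus $a_1<0<a_n$, and the ends diverge from one another. In particular, $\Sigma$ has bounded geometry and a uniform tubular neighbourhood.

Consider a flow with $\Omega$ a side of $\Sigma$. Applying (2.1) to $B_r(x)\cap\{d>\epsilon\}$ and letting $\epsilon\to0$ shows that the entropy is finite. By Lemma 2.3, over each compact part of $\Sigma$ and for $t\ll0$, the surface $M_t$ is the normal graph of a function $v>0$. This function tends smoothly to zero as $t\to-\infty$, and it solves
$$v_t=Lv+\mathcal Q(v),\qquad L=\Delta_\Sigma+|A_\Sigma|^2,\qquad|\mathcal Q(v)|\le C(|v|+|\nabla v|+|\nabla^2v|)^2.\tag{5.1}$$
The difference $u$ of two $C^3$-small solutions, one of which may be zero, solves a linear equation
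$$u_t=a^{ij}\nabla_{ij}u+b\cdot\nabla u+cu\tag{5.2}$$
whose coefficients are $C^1$-close to those of $L$.

The surface $\Sigma$ is unstable by (F5), and $|A_\Sigma|\to0$ at infinity. So the top of the $L^2$ spectrum of $L$ is a simple isolated eigenvalue $\omega_1>0$, with a positive eigenfunction $\varphi_1$. Fix $\omega\in(\omega_1/2,\omega_1)$ lying strictly above the rest of the spectrum.

The difficulty is to make the convergence to $\Sigma$ uniform. Steps 1–4 show that any departure from $\Sigma$ at time $t$ occurs at distance at least a constant times $|t|$. Step 5 uses wide pancakes to show that a departure cannot travel inward that fast.

### Step 1. Exponential decay on compact sets

*For each compact $D\subset\Sigma$, we have $\sup_Dv\le C_De^{\omega t}$ for $t\ll0$.*

Choose $\phi\in C_c^\infty(\Sigma)$ with $\int\phi^2=1$ and $\int(|A_\Sigma|^2\phi^2-|\nabla\phi|^2)>\omega$. Write (5.2) as an equation for $\log v$, integrate by parts and complete the square. For $t\ll0$ this gives
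$$\frac d{dt}\int\phi^2\log v\ge\int(|A_\Sigma|^2\phi^2-|\nabla\phi|^2)-o(1)\ge\omega .$$
Hence $\min_{\operatorname{spt}\phi}v\le Ce^{\omega t}$. The parabolic Harnack inequality gives the assertion.

### Step 2. The flow approaches $\Sigma$ on a linearly growing region

*For each small $\delta>0$ there is $C_\delta$ such that*
$$\operatorname{dist}(q,M_t)<\delta\qquad\text{for }q\in\Sigma,\ t\le-C_\delta(1+|q|).\tag{5.3}$$

Let $r=\delta/2$, and write $D_r(q)$ for intrinsic discs in $\Sigma$. Let $\psi_0$ solve the heat equation on $D_{3r}(q)$ with zero boundary values. As initial datum take a fixed nonzero radial bump function, with values in $[0,1]$ and support in $D_r(q)$.

By bounded geometry, $\psi_0$ has uniform $C^2$ bounds, and $\psi_0(\cdot,1)\ge2\gamma$ on $D_{2r}(q)$ for some $\gamma\in(0,1)$ independent of $q$. Put $\psi(\cdot,s)=\psi_0(\cdot,s)-\gamma s$. Then $(\partial_s-L)\psi\le-\gamma$ wherever $\psi\ge0$. Hence there is $\sigma_0\in(0,r)$ such that $\sigma\psi$ is a strict subsolution of (5.1) on $\{\psi\ge0\}$ whenever $0<\sigma\le\sigma_0$.

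Suppose $K_t$ misses the collar $\{p+hN(p):p\in D_r(q),\ 0\le h\le\sigma\}$. We claim that, for $0\le s\le1$, the region $K_{t+s}$ misses
$$\{p+hN(p):p\in\overline{D_{3r}(q)},\ 0\le h\le\sigma\psi(p,s)\}.$$
Indeed, $K_{t+s}$ misses $\Sigma$. So a first contact would occur on the graph of $\sigma\psi$, at an interior point where $\psi>0$. This is impossible for a strict subsolution. In particular, $K_{t+1}$ misses the collar of height $\gamma\sigma$ over $D_{2r}(q)$. This argument does not require $M_t$ to be a graph.

Now suppose $\operatorname{dist}(q,M_t)\ge\delta$, so that $K_t$ misses $B_\delta(q)$. Iterate the preceding argument along a chain of $m\le C(1+|q|)$ discs joining $q$ to a fixed point $q_0$, where $C$ depends on $\delta$. Either $t+m$ exceeds a fixed negative constant, or Step 1 gives
$$\gamma^m\sigma_0\le v(q_0,t+m)\le Ce^{\omega(t+m)}.$$
In both cases $t>-C_\delta(1+|q|)$. This proves (5.3).

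### Step 3. The density at infinity is at most $n$

Outside a bounded set, $\Omega$ consists of *gaps* between consecutive ends, and possibly of *caps* above the top end and below the bottom end. Each end borders exactly one of these pieces. With $\rho=\rho_{(0,0)}$, it therefore suffices to show that, as $t\to-\infty$, a gap contributes at most $2+o(1)$ to $\int_{M_t}\rho$ and a cap at most $1+o(1)$.

For a gap, (2.1) bounds the area of $M_t$ in its part $\{|y|<R\}$ by $2\pi R^2+O(R\log R)$, uniformly in $t$. This gives the required bound.

Consider the top cap; the bottom cap is treated in the same way. Put $a=a_n>0$. For large $z_0$, we take the cap to be the region $\Gamma\subset\{z>z_0\}$ bounded by the top end and a flat disc at height $z_0$. Fix a smooth probability density $\zeta$ supported in $(z_0,z_0+1)$. For $h>0$ put
$$\chi_h(z)=\int\zeta(s)\min\{(z-s)_+,h\}\,ds .$$
Regard $\chi_h$ as a function on $M_t\cap\Gamma$ and extend it by zero. The extension is smooth, because $M_t$ can enter $\Gamma$ only through the disc.

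Since $(\partial_t-\Delta)z=0$ and $\chi_h''\le\zeta$, we have
$$(\partial_t-\Delta)\chi_h\ge-\zeta(z)|\nabla z|^2\quad\text{on }M_t\cap\Gamma.$$
By local smooth convergence and the coarea formula, $\int_{M_t\cap\Gamma}\zeta|\nabla z|^2$ tends to the vertical flux $2\pi a$ of the top end.

Given $\epsilon>0$, choose $t_0<-1$ so negative that this integral is at most $2\pi a(1+\epsilon)$ for $t\le t_0$, and that
$$\int_{-\infty}^{t_0}\int_{M_t}\Big|\vec H+\frac{x^\perp}{2|t|}\Big|^2\rho\,dt<\epsilon .$$
We have $\rho\le1/(4\pi|t|)$ and $0\le\chi_h\le\min\{z-z_0,h\}$ on $\Gamma$. So (F1) yields, for $t\le t_0$,
$$\int_{M_t\cap\Gamma}\chi_h\rho\le C(t_0)+(1+\epsilon)\frac a2\log|t|+\epsilon h,$$
where $C(t_0)$ is independent of $h$.

For a given $t$, now take $h=\frac a2\log|t|$. On $\Gamma$ we have $z\ge a\log|x|-C$. Hence $\chi_h\ge h-C_\epsilon$ where $|x|\ge\epsilon\sqrt{|t|}$. The remaining ball carries Gaussian area at most $C\epsilon^2$. Dividing by $h$, we get
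$$\limsup_{t\to-\infty}\int_{M_t\cap\Gamma}\rho\le1+2\epsilon+C\epsilon^2 .$$
Letting $\epsilon\to0$ proves the assertion. By (F1), all Gaussian ratios of $\mathcal M$ are at most $n$.

### Step 4. There are no other sheets nearby

Put $B_\delta=2C_\delta+1$. *For every $w>0$ there is $R$ such that*
$$p\in M_t,\quad|p|\ge R,\quad t\le-B_\delta|p|,\quad d(p)\le w+1\quad\Longrightarrow\quad d(p)<2\delta.\tag{5.4}$$
It is essential that $B_\delta$ does not depend on $w$.

Suppose $(p_j,t_j)$ are counterexamples with $|p_j|\to\infty$. Rescale about them by $1/\log|p_j|$. Along a subsequence, $\Sigma$ converges to a union $\Pi$ of $n$ distinct horizontal planes, because the $a_i$ are distinct.

By (5.3), every point of $\Sigma$ within distance $|p_j|/2$ of $p_j$ is within $\delta$ of $M_t$ for all $t\le t_j+|p_j|$. The flows therefore subconverge to an eternal integral Brakke flow $\bar\mu_t$ whose support contains $\Pi\times\mathbb R$.

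All Gaussian ratios centred on $\Pi\times\mathbb R$ are at least $1$. Apply this with centre $(x,t+r^2)$ and scale $r\to0$. It follows that $\bar\mu_t\ge\mathcal H^2\llcorner\Pi$ for almost every $t$, and hence for every $t$ by Brakke's inequality.

By (F6), the mean curvature of $\bar\mu_t$ vanishes almost everywhere on $\Pi$. So $\bar\mu_t-\mathcal H^2\llcorner\Pi$ is again an integral Brakke flow. By Step 3 its density at infinity is zero, so it is empty.

By (F2), the convergence to $\Pi$ is smooth with multiplicity one. In the original scale, near $p_j$, both $M_{t_j}$ and $\Sigma$ are thus single graphs over discs of radius tending to infinity, with slopes tending to zero. By (5.3) these graphs come within $\delta$ of each other at bounded distance from $p_j$. Hence $d(p_j)\le\delta+o(1)$, a contradiction.

### Step 5. Uniform convergence

*For each small $\delta$ there is $R_\delta$ such that*
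$$\{d=5\delta\}\cap\{|x|\ge R_\delta\}\subset\operatorname{int}K_0.\tag{5.5}$$

Let $d(p)=5\delta$, with $R=|p|$ large. Say $p$ lies just above an end; the other case is symmetric. Choose $\eta\in(0,1/2)$, depending only on $\delta$ and $\Sigma$, so that the height of this end varies by less than $\delta/2$ within horizontal distance $\eta R$ of $p$. Then choose
$$w>4\pi B_\delta/\eta .$$

Let $Z$ be the solid vertical cylinder with axis through $p$, radius $\eta R$, and heights in $[z(p)-\delta,\ z(p)-\delta+w]$. The ends diverge from one another, so for large $R$
$$Z\subset\Omega\cap\{3\delta\le d\le w+1\}\cap\{R/3\le|x|\le2R\}.$$
By (5.4), $M_t$ misses $Z$ for all $t\le-2B_\delta R$. Since $Z\subset K_t$ for very negative $t$, it follows that $Z\subset\operatorname{int}K_{-2B_\delta R}$.

Take the solid pancake $P_s$ of (F7) with the same slab and axis as $Z$. There is a time $s_0=s_0(w,\delta)$ with $p\in P_{s_0}$. The radius of $P_{s_0-2B_\delta R}$ is
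$$(2\pi B_\delta/w+o(1))R<\eta R,$$
so this pancake lies in $Z$. The comparison principle gives $P_{s_0}\subset\operatorname{int}K_0$, which proves (5.5).

The remaining part of $\{d=5\delta\}$ is relatively compact in $\Omega$. So there is $t_\delta<0$ with $\{d=5\delta\}\subset\operatorname{int}K_{t_\delta}$. The surface $M_t$ is connected and has points near $\Sigma$ for $t\ll0$. Hence, after decreasing $t_\delta$, we have $M_t\subset\{d<5\delta\}$ for all $t\le t_\delta$.

During $[t_\delta,0]$, properness implies that the trajectories of $F$ meeting $\{|x|\le R_\delta\}$ stay in a bounded set. By (5.5), the other trajectories cannot cross $\{d=5\delta\}$. Since $\delta$ is arbitrary,
$$d(p)\to0\qquad\text{as }|p|+|t|\to\infty,\quad p\in M_t,\ t\le0 .$$

In particular, a point $x\in\Omega$ with $d(x)\ge\delta$ and $|x|+|t|$ large, where $t\le 0$, is not reached by the flow up to time $t$. So it lies in $K_t$. Lemma 2.3 now has two consequences.

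**(a)** For $t\ll0$, $M_t$ is the graph of $v$ over all of $\Sigma$. The function $v$ tends to zero, with all derivatives, as $|q|+|t|\to\infty$.

**(b)** The curvature of the flow is bounded for $t\le0$. Since time $0$ was arbitrary, it is bounded on $(-\infty,T']$ for every $T'<T$.

### Step 6. Uniqueness

Throughout this step, $t\ll0$.

Outside a compact set, write $M_t$ and $\Sigma$ as vertical graphs over each end. Their difference solves a linear parabolic equation with no zeroth-order term. By (a) it tends to zero as $|y|+|t|\to\infty$. The maximum principle and Step 1 therefore give $v\le Ce^{\omega t}$ on all of $\Sigma$.

Outside a larger compact set, equation (5.2) for $v$ has $c\le\omega/4$. There, for small $\theta>0$ and any $\epsilon>0$, the function
$$C'e^{\omega t-\theta|q|}+\epsilon e^{\omega t/2}$$
is a supersolution. For a suitable $C'$ independent of $\epsilon$, it dominates $v$ on the inner boundary, at very negative times, and near spatial infinity. Letting $\epsilon\to0$ gives $v\le Ce^{\omega t-\theta|q|}$. Schauder estimates give the same bound for the derivatives of $v$. Hence
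$$\|v\|_{L^2}=O(e^{\omega t}),\qquad\|\mathcal Q(v)\|_{L^2}=O(e^{2\omega t}).$$

Let $s\to-\infty$ in Duhamel's formula
$$v(t)=e^{(t-s)L}v(s)+\int_s^te^{(t-\tau)L}\mathcal Q(v(\tau))\,d\tau .$$
The integral converges and is $O(e^{2\omega t})$, because $2\omega>\omega_1$. The component of the first term orthogonal to $\varphi_1$ tends to zero, because $\omega$ lies above the rest of the spectrum. So for some constant $c_v$,
$$v(t)=c_ve^{\omega_1t}\varphi_1+O_{L^2}(e^{2\omega t}).$$

Suppose two such solutions have the same constant, and let $u$ be their difference. Choose $\epsilon>0$ with $\omega_1+\epsilon<2\omega$. Multiplying (5.2) by $u$ and integrating by parts gives
$$\frac d{dt}\|u\|_{L^2}^2\le2(\omega_1+\epsilon)\|u\|_{L^2}^2\qquad\text{for }t\ll0 .$$
Hence
$$\|u(t)\|_{L^2}\le Ce^{(\omega_1+\epsilon)(t-s)}e^{2\omega s}\to0\qquad\text{as }s\to-\infty,$$
and so $u\equiv0$.

Comparing with the zero solution shows that $c_v\ne0$. Since $v>0$, we have $c_v>0$. A time translation therefore makes the constants of any two flows equal, and the flows then agree for $t\ll0$. By (b) and (F8), they agree as long as both are defined. This proves Theorem 4. ∎

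## 6. Proof of Theorem 1

Consider an eternal flow of finite entropy. By Proposition 4.1, $M$ has genus zero.

**The nonconvex case.** By Theorem 3 and (F5), $\Omega$ is a side of a catenoid.

Suppose $\Omega$ is the side containing the axis. By (5.5), with any given time translated to $0$, each $K_t$ contains points both above and below the waist plane. Since $K_t$ is connected, it meets the closed waist disc. This disc is compact, so $\bigcap_tK_t\ne\emptyset$. By Proposition 4.1, $\Omega$ then contains a plane. This is impossible, since every plane meets the catenoid.

So $\Omega$ is the outside of the catenoid. The same is true of the reapernoid, after a rigid motion and a dilation. By Theorem 4 the two flows differ by a time translation.

**The convex case.** It remains to show that a convex eternal flow has $\int_{M_t}H^2=\infty$ for every $t$.

The set $K_t$ is noncompact, by comparison with spheres. So its recession cone $\mathcal C$ is not $\{0\}$. By nesting, $\mathcal C$ is contained in the region $\mathcal K_{-1}$ of any blow-down. Since $\Omega$ is convex, Lemma 3.1 applies. As $\lambda\ne1$, that region is a ball, a solid cylinder or a plane. Thus $\mathcal C$ lies in a plane $P$. It follows that $R^{-1}M_t\to\mathcal C$ locally in the Hausdorff sense as $R\to\infty$.

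Suppose $\int_{M_t}H^2<\infty$. Then $R^{-1}M_t$ subconverges to a varifold that is stationary in $\mathbb R^3\setminus\{0\}$. Simon's monotonicity inequality [Si] states that
$$1\le C\Big(r^{-2}|S\cap B_r(p)|+\int_{S\cap B_r(p)}H^2\Big)$$
for a properly embedded surface $S$ and $p\in S$. It shows that the support of the limit varifold in $\mathbb R^3\setminus\{0\}$ is exactly $\mathcal C\setminus\{0\}$.

The constancy theorem now gives $\mathcal C=P$. So $K_t$ is invariant under translations along $P$, and $M_t$ is flat. This contradicts $H>0$. ∎
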